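\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\err}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Optimality of partial regularity in critical nonlocal systems}
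\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35B65, 35R11, 58E20}
\keywords{Nonlocal elliptic systems, Partial regularity, Half-harmonic maps, Singular sets}

\begin{abstract}
Stationary half-harmonic maps in dimension $n$ are smooth outside a closed $\mathcal H^{n-1}$-null set. This estimate cannot be improved: every compact null subset of a hyperplane is the singular set of such a map, with values in an arbitrarily small smooth perturbation of a flat torus. When the target is the round circle, all these sets occur for one fixed translation invariant operator of order one, through the choice of the exterior datum alone. The solutions have no self-improving property.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{The size of the singular set: from local to nonlocal}
For an elliptic system of order $2s$ in $\R^n$, an $\eps$-regularity theorem usually confines the singularities of a solution to a closed set of zero $\mathcal H^{n-2s}$-measure. This is the bound suggested by scaling. We prove that, for the basic nonlocal system with critical growth, it is the exact answer.

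Let us first recall the case $s=1$. For the systems $\diver(A(x,u)Du)=0$ studied by Giusti \& Miranda \cite{GM} and Morrey \cite{Mor}, the gradient of a solution has higher integrability, and so the singular set has dimension strictly less than $n-2$; see \cite{Giu}. Harmonic maps, whose equation has critical growth, behave differently. Weak solutions can be everywhere discontinuous \cite{Riv}, minimizers are smooth outside a set of dimension at most $n-3$ \cite{SU}, and for stationary maps Evans \cite{Ev} and Bethuel \cite{Bet} proved that the singular set is $\mathcal H^{n-2}$-null. It was long conjectured that the bound $n-3$ holds for stationary maps too. Jiang, Li \& Yu \cite{JLY} have recently disproved this.

The nonlocal version of the first theory is due to De Filippis, Mingione \& Nowak \cite{DMN1,DMN2}. For $0<s<1$ and uniformly elliptic systems with kernel $a(x,x',u(x),u(x'))|x-x'|^{-n-2s}$, with $a$ uniformly continuous, they prove in \cite{DMN1} that
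\begin{equation}\label{gap}
\dim_{\mathcal H}\sing(u)\le n-2s-\gamma\qquad\text{for some }\gamma>0 .
\end{equation}
The gain $\gamma$ comes from the self-improving properties found by Kuusi, Mingione \& Sire \cite{KMS}. The nonlocal version of the second theory concerns the fractional harmonic maps of Da Lio \& Rivi\`ere \cite{DR}. For stationary $s$-harmonic maps into spheres and $n\ge2$, Millot, Pegon \& Schikorra \cite[Theorem 1.2]{MPS} prove that
\begin{equation}\label{table}
\begin{cases}
\dim_{\mathcal H}\sing(u)\le n-1 & \text{if } 0<s<1/2,\\
\mathcal H^{n-1}(\sing(u))=0 & \text{if } s=1/2,\\
\dim_{\mathcal H}\sing(u)\le n-2 & \text{if } 1/2<s<1 .
\end{cases}
\end{equation}
The first and the third bound are sharp, and both are of the form \eqref{gap}. For $s=1/2$, minimizers satisfy $\dim_{\mathcal H}\sing(u)\le n-2$ \cite[Theorem 1.3]{MPS}. The remaining question is whether stationary half-harmonic maps satisfy this bound, or at least one of the form \eqref{gap}.

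We now fix the setting. Throughout, $n\ge2$ and $|D|:=(-\Delta)^{1/2}$, so that
\[
|D|u(x)=\gamma_n\,\mathrm{p.v.}\!\int_{\R^n}\frac{u(x)-u(x')}{|x-x'|^{n+1}}\dd x'
\]
for a constant $\gamma_n>0$. Let $\Omega\subset\R^n$ be bounded and open, and let $\cN\subset\R^N$ be a smooth closed submanifold, with nearest point projection $\pi_\cN$. Given an even bounded coefficient $a\colon\R^n\to[1,\infty)$ and a smooth field $h\colon\R^n\to\R^N$, we set
\[
\cE_{a,h}(u,\Omega):=\frac{\gamma_n}{4}\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}a(x-x')\frac{|u(x)-u(x')|^2}{|x-x'|^{n+1}}\dd x\dd x'-\int_\Omega h\cdot u\dd x .
\]

\begin{definition}\label{def:stat}
A measurable map $u\colon\R^n\to\cN$ with $\cE_{a,h}(u,\Omega)<\infty$ is stationary for $\cE_{a,h}$ in $\Omega$ if
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\cE_{a,h}\big(\pi_\cN(u+t\varphi),\Omega\big)=0
\quad\text{and}\quad
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\cE_{a,h}\big(u\circ(\mathrm{id}+tX),\Omega\big)=0
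\]
for all $\varphi\in C^\infty_c(\Omega;\R^N)$ and $X\in C^\infty_c(\Omega;\R^n)$. When $a\equiv1$ and $h\equiv0$, we call $u$ a stationary half-harmonic map. The singular set $\sing(u)$ consists of the points of $\Omega$ near which $u$ has no continuous representative.
\end{definition}

For every smooth closed target, stationary half-harmonic maps satisfy
\begin{equation}\label{MS}
\mathcal H^{n-1}(\sing(u))=0 .
\end{equation}
This was obtained by Millot \& Sire \cite[Theorem 4.18 and Remark 4.24]{MS} from Scheven's theorem on harmonic maps with a free boundary \cite{Sch}; see also Moser \cite{Mos}. Our main result is a converse.

\begin{theorem}[Prescribed singular sets]\label{main}
Let $\Sigma\subset\Omega$ be a compact subset of a hyperplane. The following are equivalent.
\begin{itemize}
\item[(a)] $\mathcal H^{n-1}(\Sigma)=0$.
\item[(b)] There exist a smooth closed submanifold $\cN$ of a Euclidean space and a stationary half-harmonic map $u$ in $\Omega$, with values in $\cN$, such that $\sing(u)=\Sigma$.
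\end{itemize}
In particular, $\dim_{\mathcal H}\sing(u)$ can be any number in $[0,n-1]$, and no estimate of the form \eqref{gap} holds for stationary half-harmonic maps.
\end{theorem}

Already in the plane, then, the singular set can be a Cantor set of dimension one, whereas minimizers only have isolated singularities.

\section{Results}

Theorem \ref{main} follows from a more precise statement on the torus. We write $\T:=\R/2\pi\Z$ and $x=(x_1,z)\in\T\times\T^{n-1}$, and we identify maps on $\T^n$ with periodic maps on $\R^n$. From now on
\begin{equation}\label{K}
K\subset\T^{n-1}\ \text{is non-empty, compact and of measure zero},\qquad \Sigma:=\{0\}\times K .
\end{equation}

\subsection{The half-Laplacian and almost flat targets}
Let $k_1,\dots,k_n$ be the standard basis of $\R^n$, let $k_0:=k_1+\dots+k_n$, and define
\begin{equation}\label{phi0}
\Phi_0(x):=\big(e^{ik_l\cdot x}\big)_{l=0}^n\in\C^{n+1},\qquad \Psi_0(x,\zeta):=(\Phi_0(x),\zeta).
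\end{equation}
Then $\Psi_0$ embeds $\T^n\times\Sp^1$ in $\C^{n+2}$ as a flat homogeneous torus.

\begin{theorem}[Almost flat targets]\label{thm:torus}
Assume \eqref{K}. Every $C^\infty$-neighbourhood of $\Psi_0$ contains an embedding $\Psi$ with the following property. There is a map $u\colon\T^n\to\cN:=\Psi(\T^n\times\Sp^1)$ which is stationary half-harmonic in every bounded open subset of $\R^n$, is smooth outside $\Sigma$, and is singular at every point of $\Sigma$.
\end{theorem}

The Poisson extension of $u$ is a stationary harmonic map with free boundary on $\cN$. Hence the estimate of \cite{Sch} is optimal as well.

\subsection{Round targets}
The target can be kept round if a small smooth right-hand side is allowed.

\begin{theorem}[Smooth data]\label{thm:field}
Assume \eqref{K}. Every $C^\infty$-neighbourhood of zero contains a field $h\colon\T^n\to\R^2$ with the following property. There is a map $v\colon\T^n\to\Sp^1$ which is stationary for $\cE_{1,h}$ in every bounded open subset of $\R^n$, is smooth outside $\Sigma$, and is singular at every point of $\Sigma$.
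\end{theorem}

In a nonlocal problem such a field can be generated from far away. This gives a statement in which there is no right-hand side, and neither the operator nor the target depends on the singular set.

\begin{theorem}[One operator for all singular sets]\label{thm:kernel}
For every integer $m\ge0$ there is an even coefficient $a\in C^m(\R^n)$, with $a\ge1$ and $a-1$ compactly supported in $\R^n\setminus\overline{B_2}$, such that the following holds. For every compact $\mathcal H^{n-1}$-null set $\Sigma\subset B_1\cap\{x_1=0\}$ there is a map $u\colon\R^n\to\Sp^1$ which is stationary for $\cE_{a,0}$ in $B_1$ and has $\sing(u)=\Sigma$.
\end{theorem}

The operator in Theorem \ref{thm:kernel} is translation invariant and belongs to the class considered in \cite{DMN1}. Finally, the mechanism behind \eqref{gap} fails completely for our solutions, even when $\Sigma$ is a single point.

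\begin{theorem}[No self-improvement]\label{thm:noself}
Let $B$ be a ball centred at a point of $\Sigma$. The maps constructed in Theorems \ref{thm:torus}--\ref{thm:kernel} do not belong to $W^{t,q}(B)$ for any $t\in(0,1]$ and $q<\infty$ with $tq>1$.
\end{theorem}

By contrast, stationary $s$-harmonic maps into spheres have gradient in $L^{2,\infty}_{\rm loc}$ for every $s\in(1/2,1)$ \cite{HXZ}.

\subsection{Technical approach}

\subsubsection{A wall of bubbles}
For $\lambda>0$, the map $x_1\mapsto(x_1-i\lambda)/(x_1+i\lambda)$ is half-harmonic from $\R$ to $\Sp^1$, and its energy is $\pi$. We place one such bubble on each line orthogonal to the wall $\{x_1=0\}$, with a scale $\lambda(z)$ that vanishes exactly on $K$, and to infinite order. The energy per unit area of the wall does not depend on $\lambda$. So the wall is in equilibrium when its holes have measure zero; this is Proposition \ref{prop:inner}.

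\subsubsection{A solution to infinite order}
The wall is not a solution, and its error is not smooth. In Sections \ref{sec:RH} and \ref{sec:formal} we correct it to all orders in $R=(x_1^2+y^2+\lambda^2)^{1/2}$, where $y$ is the extension variable. Each correction is found by solving two Riemann--Hilbert problems, with bounds that are uniform as $\lambda\to0$. The final error is a smooth field, and this gives Theorems \ref{thm:field} and \ref{thm:kernel}.

\subsubsection{Absorbing the error in the target}
The half-harmonic energy depends on the embedding of the target and not only on its metric, and any change of the map is felt everywhere. Thus the error cannot be removed by a local change of metric. We use two tools instead. The first is a Borel lemma for $|D|$, Lemma \ref{lem:borel}: the Taylor series of $\phi$ and of $|D|\phi$ along a hyperplane can be prescribed independently. The second is Lemma \ref{lem:ift}, which produces extra components that exert a prescribed tangential force.

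\subsection{Earlier work and open questions}
The closest result is the one of Jiang, Li \& Yu \cite{JLY}, who construct classical stationary harmonic maps with singular sets of dimension $n-2$. Theorem \ref{main} is a nonlocal counterpart of it, although we do not use their construction. Note that restricting a symmetric local example to a half-space gives a harmonic map into a curved space, while the extension of a half-harmonic map must be a Euclidean harmonic function.

The idea of choosing a scale that vanishes to infinite order on $K$, and of absorbing the errors in smooth non-analytic data, is due to Simon \cite{Sim}, who used it for stable minimal hypersurfaces. Non-analytic targets were used earlier by White \cite{Wh} to produce non-unique tangent maps. Lemma \ref{lem:borel} is related to the theorem of Dipierro, Savin \& Valdinoci \cite{DSV}, who prescribe finite jets of $s$-harmonic functions at a point.

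Each of our examples has a non-analytic ingredient: the target, the field or the kernel. We do not decide whether \eqref{MS} can be improved for the exact half-Laplacian with a real analytic target, such as a round sphere.

\section{Preliminaries}

\subsection{Notation}
We denote the extension variable by $y\ge0$, and put $w:=x_1+iy$ and $\HH:=\{w\in\C:y>0\}$. On the torus we always take $x_1\in[-\pi,\pi]$. We identify $\R^2$ with $\C$, and a dot denotes the real scalar product. For $\zeta\in\Sp^1$, the projection onto $T_\zeta\Sp^1$ is $\Pi_\zeta\xi=\im(\bar\zeta\xi)\,i\zeta$. A smooth function is \emph{flat} on a set if it vanishes there with all its derivatives. We fix $\chi\in C^\infty([0,\infty);[0,1])$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. The letter $c$ denotes constants that may change from line to line.

\subsection{First variations}
Let $u\in H^{1/2}(\T^n;\R^N)$ be bounded, and let $U$ be its Poisson extension to $\T^n_+:=\T^n\times(0,\infty)$. Then
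\[
E(u):=\frac{\gamma_n}{4}\int_{(-\pi,\pi)^n}\int_{\R^n}\frac{|u(x)-u(x')|^2}{|x-x'|^{n+1}}\dd x'\dd x=\frac12\int_{\T^n_+}|\nabla U|^2,
\]
and $U$ minimizes the last integral among all extensions of $u$. Where $u$ is smooth, $U$ is smooth up to the boundary and $|D|u=-\partial_yU$.

For $X\in C^\infty(\T^n;\R^n)$, let $\delta E(u)[X]$ be the derivative of $E(u\circ(\mathrm{id}+tX))$ at $t=0$. A change of variables shows that it exists, and that it is obtained by inserting in the double integral the bounded factor
\begin{equation}\label{factor}
(n+1)\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}-\diver X(x)-\diver X(x').
\end{equation}
Regard $X$ as a horizontal field on $\T^n_+$, independent of $y$. Then $2E(u\circ(\mathrm{id}+tX))\le\int|\nabla(U\circ(\mathrm{id}+tX))|^2$, with equality at $t=0$. The two sides therefore have the same derivative at $t=0$, that is,
\begin{equation}\label{stress}
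\delta E(u)[X]=\int_{\T^n_+}\mathsf S_U:\nabla X,\qquad(\mathsf S_U)_{jl}:=\partial_jU\cdot\partial_lU-\tfrac12|\nabla U|^2\delta_{jl}.
\end{equation}

\begin{lemma}\label{lem:crit}
Let $u\in H^{1/2}(\T^n;\cN)$ be smooth on $\{x_1\ne0\}$, and let $h\in C^\infty(\T^n;\R^N)$. Assume that
\begin{itemize}
\item[(i)] $|D|u-h$ is orthogonal to $T_u\cN$ at every point of $\{x_1\ne0\}$;
\item[(ii)] $\delta E(u)[X]+\sum_j\int_{\T^n}u\cdot\partial_j(X_jh)\dd x=0$ for all $X\in C^\infty(\T^n;\R^n)$.
\end{itemize}
Then $u$ is stationary for $\cE_{1,h}$ in every bounded open subset of $\R^n$.
\end{lemma}

\begin{proof}
The two derivatives in Definition \ref{def:stat} are given by absolutely convergent integrals that are linear in $\varphi$ and in $X$; for the second one see \eqref{factor}. By periodicity of $u$ and $h$, they equal the derivatives of $E(u)-\int_{\T^n}h\cdot u$ along the periodizations of $\varphi$ and $X$. The second one vanishes by (ii). The first one is $\langle|D|u-h,\psi\rangle$, where $\psi\in H^{1/2}\cap L^\infty(\T^n)$ is the projection of the periodized $\varphi$ onto $T_u\cN$.

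Points of $\T$ have zero $H^{1/2}$-capacity. So there are smooth functions $\eta_j\colon\T\to[0,1]$, equal to $1$ near $0$, with $\eta_j\to0$ in $H^{1/2}(\T)$. The fields $(1-\eta_j(x_1))\psi$ are smooth and tangent to $\cN$, hence $\langle|D|u-h,(1-\eta_j)\psi\rangle=0$ by (i). They are bounded in $H^{1/2}$ and converge to $\psi$ in $L^2$. Thus they converge weakly in $H^{1/2}$, and $\langle|D|u-h,\psi\rangle=0$.
\end{proof}

\subsection{The scale function and symbol classes}
Choose $\varrho\in C^\infty(\T^{n-1};[0,1])$ whose zero set is exactly $K$. For a parameter $\eps\in(0,1]$ we define
\[
\lambda(z):=\eps e^{-1/\varrho(z)},\qquad R:=(|w|^2+\lambda^2)^{1/2},\qquad p:=w+i\lambda,
\]
with $\lambda=0$ on $K$. All the functions constructed below are families depending on $\eps$, which we omit from the notation. Since $1/\varrho\le\log(1/\lambda)$, we have
\begin{equation}\label{lambda}
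|\partial^\beta\lambda|\le c\lambda^{1-\theta},\qquad\lambda(z)\le c\dist(z,K)^N
\end{equation}
for all $\beta$, $\theta>0$ and $N\ge1$, with constants independent of $\eps$.

\begin{definition}\label{def:S}
For $k\in\Z$, the class $\cS^k$ consists of the families of smooth functions $F\colon\overline\HH\times(\T^{n-1}\setminus K)\to\C$ such that
\[
|\partial^\alpha_{x_1,y}\partial_z^\beta F|\le c\,\lambda^{-\theta}R^{k-|\alpha|}\qquad\text{when }|w|\le L,
\]
for all $\alpha,\beta$ and all $\theta,L>0$, with $c=c(\alpha,\beta,\theta,L)$ independent of $\eps$. We use the same notation for functions defined only on $\{y=0\}$. We set $\lambda\cS^k:=\{\lambda F:F\in\cS^k\}$ and $\cS^\infty:=\bigcap_k\cS^k$.
\end{definition}

The following rules follow from \eqref{lambda} and from $\lambda\le R\le|p|\le2R$ on $\overline\HH$.
\begin{itemize}
\item[(S1)] $\cS^k\cS^l\subset\cS^{k+l}$ and $\cS^{k+1}\subset\cS^k$. A derivative in $(x_1,y)$ lowers $k$ by one. A derivative in $z$ preserves both $\cS^k$ and $\lambda\cS^k$.
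\item[(S2)] $\lambda\in\cS^1$, $p^{\pm1}\in\cS^{\pm1}$, $R^{\pm2}\in\cS^{\pm2}$, and $\log(i\bar p)=\log(\lambda+y+ix_1)\in\cS^0$.
\item[(S3)] If $F\in\cS^k$ satisfies the bounds of $\cS^l$ on $\{R\le\delta\}$, for a fixed $\delta>0$, then $F\in\cS^l$.
\item[(S4)] If $F\in\lambda\cS^k$ is extended by zero to $z\in K$, it is smooth outside $\{w=0,\ z\in K\}$. If $F\in\lambda\cS^\infty$, the extension is smooth everywhere and tends to zero in $C^\infty_{\rm loc}$ as $\eps\to0$.
\end{itemize}
For (S4), note that each derivative of $F$ is locally bounded by $c\lambda^{1/2}$ times a power of $R$, and that $\lambda^{1/2}$ vanishes to infinite order on $K$ and is at most $\eps^{1/2}$. We always use this extension.

\subsection{Tempered and negligible families}
Let $F$ be a family of smooth functions on $\T^n\setminus\Sigma$, defined for small $\eps$. We call $F$ \emph{tempered} if for each $\alpha$ there are $c,N$, independent of $\eps$, such that $|\partial^\alpha F|\le cR^{-N}$. We call $F$ \emph{negligible} if, for all $\alpha$ and $N$, the quantity $\sup R^{-N}|\partial^\alpha F|$ is finite and tends to zero as $\eps\to0$. Both classes are closed under differentiation. We shall use three facts.
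\begin{itemize}
\item[(N1)] The product of a tempered family and a negligible one is negligible.
\item[(N2)] A negligible family extends smoothly to $\T^n$, because $R\le c\dist(\cdot,\Sigma)$, and it tends to zero in $C^\infty(\T^n)$.
\item[(N3)] Boundary values of elements of $\lambda\cS^\infty$ supported in $\{|w|\le1\}$ are negligible. By Taylor's formula, so are families that are flat on $\{x_1=0\}$ and tend to zero in $C^\infty(\T^n)$.
\end{itemize}

\section{Riemann--Hilbert problems with a degenerating scale}\label{sec:RH}

\begin{lemma}\label{lem:cauchy}
Let $k\ge-1$.
\begin{itemize}
\item[(i)] For $F\in\cS^k$ there is $G\in\cS^{k+1}$ such that $\partial_{\bar w}G=F$ when $|w|\le1$.
\item[(ii)] For a real boundary function $f\in\cS^k$ there is $H\in\cS^k$, holomorphic in $w$, such that $\re H=f$ when $y=0$ and $|x_1|\le1$. This also holds for $k=-2$ if $f$ is odd in $x_1$.
\end{itemize}
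The same statements hold for the classes $\lambda\cS^k$.
\end{lemma}

\begin{proof}
The last assertion is clear, since $\lambda$ does not depend on $w$. After multiplying by $\chi(|w|/2)$, we may assume that the data are supported in $\{|w|\le2\}$. Define
\[
\mathsf TF(w):=\frac1\pi\int_\HH\frac{F(\omega)}{w-\omega}\dd\mathcal L^2(\omega),\qquad\mathsf Cf(w):=\frac1{\pi i}\int_\R\frac{f(t)}{t-w}\dd t .
\]
Then $\partial_{\bar w}\mathsf TF=F$ in $\HH$, the function $\mathsf Cf$ is holomorphic, and $\re\mathsf Cf=f$ on $\{y=0\}$ when $f$ is real.

\emph{Step 1: $\mathsf T$ maps $\cS^{-1}$ to $\cS^0$, and $\mathsf C$ maps $\cS^{-1}$ to $\cS^{-1}$.} Both operators commute with $\partial_z$ and $\partial_1$. Derivatives in $y$ are recovered from $\partial_y=i\partial_1-2i\partial_{\bar w}$. So it is enough to estimate $\partial_1^j$ for fixed $z$.

Fix $w_0\in\HH$ and let $R_0:=R(w_0)$. Split the data by means of $\chi_0:=\chi(2|\cdot-w_0|/R_0)$. On the support of $\chi_0$ we have $R_0/2\le R\le3R_0/2$. If $g$ is supported in an interval of length $R_0$ centred at $\re w_0$, subtracting $g(\re w_0)$ under the integral gives $|\mathsf Cg(w_0)|\le c\|g\|_\infty+cR_0\|g'\|_\infty$. Putting the derivatives on the data, we obtain
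\[
|\partial_1^j\mathsf T(\chi_0F)(w_0)|\le c\lambda^{-\theta}R_0^{-j},\qquad|\partial_1^j\mathsf C(\chi_0f)(w_0)|\le c\lambda^{-\theta}R_0^{-1-j}.
\]
On the support of $1-\chi_0$ we have $|\omega-w_0|\ge R_0/4$, and hence $R(\omega)\le5|\omega-w_0|$. Putting the derivatives on the kernel, we obtain
\begin{align*}
|\partial_1^j\mathsf T((1-\chi_0)F)(w_0)|&\le c\lambda^{-\theta}R_0^{-j}\int_{|\omega|\le2}R^{-2}\dd\mathcal L^2,\\
|\partial_1^j\mathsf C((1-\chi_0)f)(w_0)|&\le c\lambda^{-\theta}R_0^{-1-j}\int_{-2}^2R^{-1}\dd t .
\end{align*}
Both integrals are at most $c\log(4/\lambda)\le c\lambda^{-\theta}$. As $\theta>0$ is arbitrary, the claim follows.

\emph{Step 2: other orders.} For (i), take $G:=p^{k+1}\mathsf T(p^{-k-1}F)$. For (ii) we use the identity
\[
\mathsf C(pg)=p\,\mathsf Cg+\frac1{\pi i}\int_\R g\dd t .
\]
If $k=0$, apply it to $g=f/p\in\cS^{-1}$ to get $\mathsf Cf\in\cS^0$. If $k=-2$ and $f$ is odd, apply it to $g=f$ to get $\mathsf Cf=p^{-1}\mathsf C(pf)\in\cS^{-2}$. If $k\ge1$, choose an integer $l$ with $k-2l\in\{-1,0\}$ and take $H:=(w^2+\lambda^2)^l\,\mathsf C(R^{-2l}f)$. This works because $w^2+\lambda^2=R^2$ on $\{y=0\}$.
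\end{proof}

The harmonic extension of the bubble with scale $\lambda$ is
\begin{equation}\label{V0}
V_0:=\frac{w-i\lambda}{w+i\lambda}=1-\frac{2i\lambda}{p},\qquad V_0-1\in\lambda\cS^{-1}.
\end{equation}
It is holomorphic in $w$. On $\{y=0\}$ it satisfies $|V_0|=1$ and $V_0p^2=R^2$. We now solve the problem linearized at $V_0$.

\begin{lemma}\label{lem:linear}
Let $F\in\lambda\cS^{k-2}$, and let $f_2\in\lambda\cS^k$ and $f_3\in\lambda\cS^{k-1}$ be real boundary functions. Assume that either $k\ge2$, or
\begin{equation}\label{first}
k=1,\qquad F=-\Delta_zV_0,\qquad f_2=f_3=0 .
\end{equation}
Then there is $W\in\lambda\cS^k$ such that, for $|w|\le1$,
\[
4\partial_w\partial_{\bar w}W=F,\qquad
2\re(\overline{V_0}W)\big|_{y=0}=f_2,\qquad
\re(\overline{V_0}\,\partial_{\bar w}W)\big|_{y=0}=f_3 .
\]
\end{lemma}

\begin{proof}
All identities below are understood for $|w|\le1$. We first look for $Q=\overline{\partial_{\bar w}W}$, which must satisfy
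\begin{equation}\label{RH1}
\partial_{\bar w}Q=\overline F/4,\qquad\re(V_0Q)\big|_{y=0}=f_3 .
\end{equation}
Take $G\in\lambda\cS^{k-1}$ with $\partial_{\bar w}G=\overline F/4$, and set
\[
f:=R^{-2}\big(f_3-\re(V_0G)\big)\big|_{y=0}\in\lambda\cS^{k-3}.
\]
If $k\ge2$, Lemma \ref{lem:cauchy}(ii) applies to $f$. In the case \eqref{first} we make the explicit choice
\[
G:=-\tfrac i2\,\Delta_z\big(\lambda\log(\lambda+y+ix_1)\big)\in\lambda\cS^0 .
\]
It is admissible because $\overline F=-2i\Delta_z(\lambda/\bar p)$. The reflection $x_1\mapsto-x_1$ turns $G$ into $-\overline G$ and $V_0$ into $\overline{V_0}$. Hence $f$ is odd, and Lemma \ref{lem:cauchy}(ii) applies again. In both cases we get a holomorphic $H\in\lambda\cS^{k-3}$ with $\re H=f$ on the boundary. Since $V_0p^2=R^2$ there, $Q:=G+p^2H\in\lambda\cS^{k-1}$ solves \eqref{RH1}.

Next, take $G'\in\lambda\cS^k$ with $\partial_{\bar w}G'=\overline Q$. Take a holomorphic $H'\in\lambda\cS^k$ with $\re H'=f_2/2-\re(\overline{V_0}G')$ on the boundary. Then $W:=G'+V_0H'$ has the required properties.
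\end{proof}

\section{A solution to infinite order}\label{sec:formal}

For a complex function $V$ we consider the three errors
\[
\err_1(V):=\Delta V=4\partial_w\partial_{\bar w}V+\Delta_zV,\qquad
\err_2(V):=|V|^2-1,\qquad
\err_3(V):=\re(\overline V\partial_{\bar w}V),
\]
where the last two are evaluated on $\{y=0\}$. They all vanish when $V$ is the extension of a smooth half-harmonic map into $\Sp^1$, because
\begin{equation}\label{neumann}
\im(\overline V\partial_yV)\big|_{y=0}=\tfrac12\partial_1\err_2(V)-2\err_3(V).
\end{equation}

\begin{proposition}\label{prop:formal}
There is a family $V$ such that $V-V_0\in\lambda\cS^1$, $V=1$ for $|w|\ge1$, and $\err_j(V)\in\lambda\cS^\infty$ for $j=1,2,3$.
\end{proposition}

\begin{proof}
We say that $V\in V_0+\lambda\cS^1$ has \emph{order $k$} if
\[
\err_1(V)\in\lambda\cS^{k-2},\qquad\err_2(V)\in\lambda\cS^k,\qquad\err_3(V)\in\lambda\cS^{k-1}.
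\]
By (S1), this property is not affected by adding to $V$ an element of $\lambda\cS^k$.

\emph{Step 1: raising the order.} The function $V_0$ has order $1$, with errors $(\Delta_zV_0,0,0)$. Suppose that $V=V_0+W$ has odd order $k$, with $W=0$ if $k=1$. Let $W_k\in\lambda\cS^k$ be given by Lemma \ref{lem:linear} with $(F,f_2,f_3)=-(\err_1,\err_2,\err_3)(V)$. Since $\partial_{\bar w}V_0=0$, for $|w|\le1$ we have
\begin{align*}
\err_1(V+W_k)&=\Delta_zW_k,\\
\err_2(V+W_k)&=2\re(\overline WW_k)+|W_k|^2,\\
\err_3(V+W_k)&=\re\big(\overline W\partial_{\bar w}W_k+\overline{W_k}\partial_{\bar w}W+\overline{W_k}\partial_{\bar w}W_k\big).
\end{align*}
The right-hand sides belong to $\lambda\cS^k$, $\lambda^2\cS^{k+1}$ and $\lambda^2\cS^k$, respectively. As $\lambda\in\cS^1$, rule (S3) shows that $V+W_k$ has order $k+2$. By induction we get $W_k\in\lambda\cS^k$ for all odd $k\ge1$, such that $V_0+W_1+\dots+W_k$ has order $k+2$.

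\emph{Step 2: summation.} Each class $\lambda\cS^k$ is a Fr\'echet space, with countably many seminorms given by the best constants in Definition \ref{def:S}. The functions $\chi(R^2/\delta)$, $0<\delta\le1$, are bounded in $\cS^0$ and supported in $\{R^2\le\delta\}$. Hence $\chi(R^2/\delta)W_k\to0$ in $\lambda\cS^j$ as $\delta\to0$, for every $j<k$. Choose $\delta_k\le1$ so that, for $1\le j<k$, the first $k$ seminorms of $\chi(R^2/\delta_k)W_k$ in $\lambda\cS^j$ are at most $2^{-k}$. Set
\[
V:=1+\chi(|w|^2)(V_0-1)+\sum_{k\text{ odd}}\chi(R^2/\delta_k)W_k .
\]
Then $V=1$ for $|w|\ge1$, and the sum of the terms of index larger than $k$ belongs to $\lambda\cS^{k+2}$. By (S3), each cut-off changes the corresponding term by an element of $\lambda\cS^\infty$. Thus $V-(V_0+W_1+\dots+W_k)\in\lambda\cS^{k+2}$, and $V$ has order $k+2$ for every odd $k$.
\end{proof}

We regard $V$ as a function on $\T^n\times[0,\infty)$. By (S4) it is smooth outside $\Sigma\times\{0\}$, and $V=1$ when $z\in K$ and $w\ne0$. Since $\err_2(V)\to0$ uniformly, we have $1/2\le|V|\le2$ on $\{y=0\}$ for small $\eps$. From now on $\eps$ is this small, and we define
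\[
v:=\frac{V}{|V|}\Big|_{y=0}\colon\T^n\setminus\Sigma\to\Sp^1,\qquad\sigma:=-\partial_yV\big|_{y=0}.
\]
The families $v$, $\sigma$ and $|V|^{\pm1}$ are tempered. From \eqref{lambda} and \eqref{V0} we also have
\begin{equation}\label{grad}
|\nabla_wV_0|\le\frac{c\lambda}{R^2},\qquad|\nabla_zV_0|\le\frac{c\lambda^{1/2}}{R},\qquad|\nabla(V-V_0)|\le c .
\end{equation}

\begin{proposition}\label{prop:v}
The map $v$ has the following properties.
\begin{itemize}
\item[(i)] Its Poisson extension is $V-Z$, where $Z$ is smooth on $\T^n\times[0,\infty)$ and $\nabla Z$ decays exponentially in $y$.
\item[(ii)] On $\T^n\setminus\Sigma$ we have $|D|v=\sigma+g$, where $g\to0$ in $C^\infty(\T^n)$ as $\eps\to0$. Moreover, $\Pi_v\sigma$ is negligible.
\item[(iii)] $v\in H^{1/2}(\T^n)\cap W^{1,1}(\T^n)$.
\item[(iv)] $v$ is smooth outside $\Sigma$ and singular at every point of $\Sigma$.
\end{itemize}
\end{proposition}

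\begin{proof}
On $\{y=0\}$, the difference $V-v=v\,\err_2(V)/(1+|V|)$ is negligible by (N1) and (N3). By (S4), $\Delta V$ extends to a smooth function, supported in $\{y\le1\}$, which tends to zero in $C^\infty$. Let $Z$ be the bounded solution of
\[
\Delta Z=\Delta V\ \text{ in }\T^n_+,\qquad Z=V-v\ \text{ on }\{y=0\}.
\]
The data are smooth and tend to zero in $C^\infty$. So $Z$ is smooth up to the boundary, its gradient decays exponentially, and $g:=\partial_yZ|_{y=0}$ tends to zero in $C^\infty$. The function $V-Z$ is bounded and harmonic, and it takes the boundary values $v$ continuously outside the null set $\Sigma$. It is therefore the Poisson extension of $v$, and $|D|v=\sigma+g$. By \eqref{neumann},
\[
\Pi_v\sigma=-|V|^{-1}\big(\tfrac12\partial_1\err_2(V)-2\err_3(V)\big)\,iv ,
\]
which is negligible. This proves (i) and (ii).

The integral of $\lambda^2R^{-4}+\lambda R^{-2}$ over $\{|w|\le1\}$ is bounded uniformly in $z$. Hence $\nabla(V-Z)\in L^2(\T^n_+)$ by \eqref{grad}, and $v\in H^{1/2}$. Also, $|\nabla v|\le c(1+\lambda R^{-2})$ on $\T^n\setminus\Sigma$, and $\int_\R\lambda R^{-2}\dd x_1\le\pi$. Almost every line parallel to a coordinate axis misses $\Sigma$, so $v\in W^{1,1}$.

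Finally, let $z_0\in K$. Then $v(x_1,z_0)=1$ for $x_1\ne0$. On the other hand $K$ has empty interior, and $V-V_0\in\lambda\cS^1$ gives
\begin{equation}\label{values}
v(0,z)\to-1,\qquad v(\lambda(z),z)\to-i\qquad\text{as }z\to z_0,\ z\notin K .
\end{equation}
All these values are taken at points where $v$ is smooth. Hence $v$ has no continuous representative near $(0,z_0)$.
\end{proof}

\section{Inner variations across the wall}

Here $\eps$ is fixed. The next proposition says that the singular set exerts no force.

\begin{proposition}\label{prop:inner}
Let $\phi\in C^\infty(\T^n;\C)$ and $b:=v+\phi$. Assume that the functions $f_j:=\partial_jb\cdot|D|b$, defined on $\T^n\setminus\Sigma$, are integrable. Then
\[
\delta E(b)[X]=\int_{\T^n}f\cdot X\dd x\qquad\text{for all }X\in C^\infty(\T^n;\R^n).
\]
\end{proposition}

\begin{proof}
Let $B$ be the Poisson extension of $b$, and let $\mathsf S:=\mathsf S_B\in L^1(\T^n_+)$. Write $X=(X_1,X')$, $r:=|w|$ and $\chi_\delta:=\chi(r/\delta)$ for $0<\delta<1$. By \eqref{stress},
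\begin{equation}\label{split}
\delta E(b)[X]=\int\mathsf S:\nabla\big((1-\chi_\delta)X\big)+\int\chi_\delta\,\mathsf S:\nabla X+\int\mathsf S(\nabla\chi_\delta,X).
\end{equation}
Since $B$ is harmonic, $\diver\mathsf S=0$. The field $(1-\chi_\delta)X$ is horizontal and vanishes near $\{w=0\}$. Integrating by parts, the first term equals $\int_{\T^n}(1-\chi_\delta)f\cdot X$, which tends to $\int f\cdot X$ as $\delta\to0$. The second term tends to zero. It remains to compute the limit of the third.

\emph{Step 1: the leading part.} By Proposition \ref{prop:v}(i) and \eqref{grad}, the gradient of $B-V_0$ is bounded on $\{r\le1\}$. Moreover $|\nabla V_0|+|\nabla_zV_0|^2\le c(1+\lambda R^{-2})$. Since $V_0$ is conformal in $w$, the terms of $\mathsf S$ that are quadratic in $\nabla_wV_0$ cancel in the $w$-plane. If $\mathbf e_r$ is the radial unit vector of that plane, we get
\[
\mathsf S(\mathbf e_r,X)=\partial_rV_0\cdot(X'\cdot\nabla_zV_0)+O(1+\lambda R^{-2}).
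\]
We may replace $X'(x_1,z)$ by $X'(0,z)$, because $r|\partial_rV_0||\nabla_zV_0|\le c\lambda R^{-2}$. The gradient of $\chi_\delta$ is bounded by $c/\delta$ and supported in $\{\delta/2\le r\le\delta\}$. Hence the error terms contribute at most
\[
c\,\delta+c\int_{\T^{n-1}}\frac{\lambda\delta}{\lambda^2+\delta^2}\dd z
\]
to the third term in \eqref{split}. This tends to zero by dominated convergence.

\emph{Step 2: the leading part is a derivative.} For $z\notin K$ we have $V_0=\omega(w/\lambda)$, with $\omega(\xi):=(\xi-i)/(\xi+i)$. Thus $\nabla_zV_0=-r\,\partial_rV_0\,\nabla\lambda/\lambda$ and $|\partial_rV_0|=|\omega'(w/\lambda)|/\lambda$. Define
\[
\Theta(t):=\int_\HH\chi(t|\xi|)\,|\omega'(\xi)|^2\dd\mathcal L^2(\xi),\qquad t\ge0 .
\]
Since $|\omega'(\xi)|\le c(1+|\xi|)^{-2}$, we have $\Theta\in C^1([0,\infty))$. Also, $\Theta(0)=\pi$ is the area of the unit disc, and $\Theta(t)\to0$ as $t\to\infty$. The substitution $w=\lambda\xi$ gives
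\[
\int_\HH\frac1\delta\chi'\Big(\frac r\delta\Big)\,\partial_rV_0\cdot\nabla_zV_0\dd\mathcal L^2(w)=-\frac{\nabla\lambda}{\delta}\,\Theta'\Big(\frac\lambda\delta\Big)=-\nabla_z\Big[\Theta\Big(\frac\lambda\delta\Big)\Big].
\]
For $z\in K$ both sides vanish. Integrating by parts in $z$, we conclude that
\[
\lim_{\delta\to0}\int\mathsf S(\nabla\chi_\delta,X)=\lim_{\delta\to0}\int_{\T^{n-1}}\Theta\Big(\frac\lambda\delta\Big)\diver_zX'(0,z)\dd z=\pi\int_K\diver_zX'(0,z)\dd z .
\]
The last integral is zero, because $K$ has measure zero.
\end{proof}

\section{Round targets: Proof of Theorems \ref{thm:field} and \ref{thm:kernel}}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Set $h:=g+\Pi_v\sigma$. By Proposition \ref{prop:v}(ii) and (N2), $h$ is smooth and tends to zero in $C^\infty(\T^n)$ as $\eps\to0$. Outside $\Sigma$ we have $\Pi_v(|D|v-h)=0$, which is condition (i) of Lemma \ref{lem:crit}. Since $\partial_jv$ is tangent to $\Sp^1$, it follows that $\partial_jv\cdot|D|v=\partial_jv\cdot h\in L^1$. Proposition \ref{prop:inner} with $\phi=0$ and the fact that $v\in W^{1,1}$ give
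\[
\delta E(v)[X]=\sum_j\int_{\T^n}X_j\,\partial_jv\cdot h\dd x=-\sum_j\int_{\T^n}v\cdot\partial_j(X_jh)\dd x .
\]
This is condition (ii). The singular set is identified in Proposition \ref{prop:v}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
If $\Sigma$ is empty we take a constant map. Otherwise $\Sigma=\{0\}\times K$, and we regard $K$ as a subset of $\T^{n-1}$.

\emph{Step 1: the coefficient.} Choose $\kappa\in C^m_c(B_4)$ with $\kappa\ge0$ and
\[
\kappa(\xi)=\prod_{l=1}^n\frac{\max\{\xi_l,0\}^{m+1}}{(m+1)!}\qquad\text{in }B_3 .
\]
The operator $\mathsf P:=(\partial_1\cdots\partial_n)^{m+2}$, of order $d:=n(m+2)$, satisfies $\mathsf P\kappa=\delta_0$ in $B_3$. Hence
\begin{equation}\label{fund}
\kappa*\mathsf P\eta=\eta\quad\text{in }B_1,\qquad\text{for all }\eta\in C_c^\infty(B_2).
\end{equation}
Let $L\ge10$ be a number to be fixed in terms of $n$ and $m$. For $j=0,\dots,3$ let $\mathbf q_j:=(L+10j,0,\dots,0)$, and define
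\[
\kappa_L(\xi):=\sum_{j=0}^3\big[\kappa(\xi-\mathbf q_j)+\kappa(-\xi-\mathbf q_j)\big],\qquad a(\xi):=1+\gamma_n^{-1}|\xi|^{n+1}\kappa_L(\xi).
\]

\emph{Step 2: the exterior datum.} Let $v$ and $h$ be as in Theorem \ref{thm:field}. Let $\mathcal B$ be the set of continuous $\psi\colon\R^n\to\C$ that vanish outside $B_2$ and satisfy $|\psi|\le1$. For $\psi\in\mathcal B$ set
\[
\vartheta_0=-\vartheta_2:=\arcsin\big(\tfrac12\im\psi\big),\qquad\vartheta_1=-\vartheta_3:=-\arcsin\big(\tfrac12\re\psi\big).
\]
Then $\sum_ji^je^{i\vartheta_j}=\psi$. We define $u_\psi\colon\R^n\to\Sp^1$ on the eight disjoint balls $B_5(\pm\mathbf q_j)$ by
\[
u_\psi(x+\mathbf q_j):=i^j,\qquad u_\psi(x-\mathbf q_j):=i^je^{i\vartheta_j(x)}\qquad(x\in B_5),
\]
and we let $u_\psi:=v$ elsewhere. Since $\sum_ji^j=0$, we have $\kappa_L*u_\psi=\kappa*\psi$ in $B_1$. For $x\in B_2$ put
\[
T\psi(x):=\gamma_n\int_{\R^n}\frac{u_\psi(x')-v(x')}{|x-x'|^{n+1}}\dd x' .
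\]
This function is smooth and, with $c=c(n,m)$,
\[
\|T\psi\|_{C^d(B_2)}\le cL^{-n-1},\qquad\|T\psi-T\tilde\psi\|_{C^d(B_2)}\le cL^{-n-1}\|\psi-\tilde\psi\|_\infty .
\]
Fix $\eta_0\in C^\infty_c(B_2)$ with $\eta_0=1$ on $B_1$. Choose $L=L(n,m)$ large, and then take $\|h\|_{C^d}$ small. With these choices, $\psi\mapsto\mathsf P(\eta_0(h-T\psi))$ is a contraction of $\mathcal B$. By \eqref{fund}, its fixed point $\psi$ satisfies
\begin{equation}\label{control}
\kappa_L*u_\psi+T\psi=h\qquad\text{in }B_1 .
\end{equation}

\emph{Step 3: stationarity.} Let $u:=u_\psi$. Let $\tilde u$ be an $\Sp^1$-valued map of finite energy that agrees with $u$ outside $B_1$. Let $\tilde v$ be equal to $\tilde u$ in $B_1$ and to $v$ outside. We have $a(x-x')=1$ for $x,x'\in B_1$, and $|\zeta-\zeta'|^2=2-2\,\zeta\cdot\zeta'$ on $\Sp^1$. Together with \eqref{control}, this gives
\[
\cE_{a,0}(\tilde u,B_1)=\cE_{1,0}(\tilde v,B_1)-\int_{B_1}\tilde v\cdot(\kappa_L*u+T\psi)\dd x+c_0=\cE_{1,h}(\tilde v,B_1)+c_0,
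\]
where $c_0$ does not depend on $\tilde u$. Both variations in Definition \ref{def:stat} preserve the exterior values. So $u$ is stationary for $\cE_{a,0}$ in $B_1$, because $v$ is stationary for $\cE_{1,h}$. Since $u=v$ in $B_1$, we have $\sing(u)=\Sigma$.
\end{proof}

\section{A Borel lemma for the half-Laplacian}

To put the error into the target we need it to be negligible, whereas the term $g$ in Proposition \ref{prop:v} is only smooth. The next lemma removes its Taylor series along the wall. Let $\cI$ be the closed subspace of $C^\infty(\T^n;\C)$ consisting of the functions that are flat on $\{x_1=0\}$.

\begin{lemma}\label{lem:borel}
For every $g\in C^\infty(\T^n;\C)$ there is $\phi\in\cI$ such that $|D|\phi-g\in\cI$. If $g$ is a family that tends to zero in $C^\infty$ as $\eps\to0$, then $\phi$ can be chosen to tend to zero in $C^\infty$ too.
\end{lemma}

\begin{proof}
\emph{Step 1: one derivative at a time.} Let $j\ge0$, $g_j\in C^\infty(\T^{n-1};\C)$ and $\delta>0$. We claim that there is $\phi_j\in\cI$ with $\|\phi_j\|_{C^j}\le\delta$ and
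\begin{equation}\label{jets}
\partial_1^l|D|\phi_j(0,\cdot)=\delta_{lj}\,g_j\qquad\text{for }0\le l\le j .
\end{equation}
For $\beta\in C^\infty_c((1,2))$, the half-Laplacian on the real line satisfies
\[
(|D|\beta)^{(l)}(0)=\frac1{2\pi}\int_\R(it)^l|t|\,\widehat\beta(t)\dd t=-\frac{(l+1)!}{\pi}\int_1^2\frac{\beta(t)}{t^{l+2}}\dd t .
\]
These functionals of $\beta$ are linearly independent. So we can choose $\beta_0,\dots,\beta_j\in C_c^\infty((1,2))$ with $(|D|\beta_m)^{(l)}(0)=\delta_{lm}$ for $0\le l,m\le j$.

Let $N\ge1$. For $\xi\in\Z^{n-1}$ put $\mu=\mu_\xi:=N(1+|\xi|)$, and regard $\beta_m(\mu x_1)$ as a function on $\T$. Expanding it in Fourier series, we find
\[
\partial_1^l|D|\big[\beta_m(\mu x_1)e^{i\xi\cdot z}\big]\Big|_{x_1=0}=\mu^{l+1}M_{lm}\,e^{i\xi\cdot z},
\]
where
\[
M_{lm}:=\frac1{2\pi\mu}\sum_{\nu\in\Z}\Big(\frac{i\nu}\mu\Big)^l\,\frac{\sqrt{\nu^2+|\xi|^2}}{\mu}\;\widehat\beta_m\Big(\frac\nu\mu\Big).
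\]
The quotient $\sqrt{\nu^2+|\xi|^2}/\mu$ differs from $|\nu|/\mu$ by at most $1/N$. Up to an error $O(1/N)$, then, $M_{lm}$ is a Riemann sum of mesh at most $1/N$ for $(|D|\beta_m)^{(l)}(0)$. Hence the matrix $M=M(\xi,N)$ tends to the identity as $N\to\infty$, uniformly in $\xi$. For large $N$ we have $|M^{-1}|\le c$, and we define
\[
\phi_j:=\sum_{\xi\in\Z^{n-1}}\widehat g_j(\xi)\,\mu^{-j-1}\sum_{m=0}^j(M^{-1})_{mj}\,\beta_m(\mu x_1)\,e^{i\xi\cdot z}.
\]
The term of index $\xi$ has $C^k$-norm at most $c_k|\widehat g_j(\xi)|\mu_\xi^{k-j-1}$. So the series converges in $C^\infty$, its sum belongs to $\cI$, and $\|\phi_j\|_{C^j}\le c/N$. Condition \eqref{jets} holds by construction. The claim follows by taking $N$ large.

\emph{Step 2: summation.} Apply Step 1 inductively, with $\delta=2^{-j}$ and
\[
g_j:=\partial_1^j\Big(g-\sum_{l<j}|D|\phi_l\Big)(0,\cdot).
\]
The series $\phi:=\sum_j\phi_j$ converges in $C^\infty$ to an element of $\cI$. By \eqref{jets}, all the derivatives $\partial_1^j(|D|\phi-g)$ vanish on $\{x_1=0\}$. Hence $|D|\phi-g\in\cI$.

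We have shown that the continuous linear map $\cI\to C^\infty/\cI$ induced by $|D|$ is onto. Both spaces are Fr\'echet, so this map is open. This gives the last assertion.
\end{proof}

\section{Building the target: Proof of Theorems \ref{main}, \ref{thm:torus} and \ref{thm:noself}}

\subsection{Prescribing a tangential force}
Recall the definition of $\Phi_0$ in \eqref{phi0}.

\begin{lemma}\label{lem:ift}
Let $f$ be a family in $C^\infty(\T^n;\R^n)$, with mean zero, that tends to zero in $C^\infty$ as $\eps\to0$. For small $\eps$ there are smooth maps $\Phi\colon\T^n\to\C^{n+1}$ such that $\Phi\to\Phi_0$ in $C^\infty$ and
\[
\partial_j\Phi\cdot|D|\Phi=-f_j\qquad\text{for }j=1,\dots,n .
\]
\end{lemma}

\begin{proof}
We look for $\Phi$ in the form $\Phi_Y(x):=\Phi_0(x+Y(x))$, with $Y\colon\T^n\to\R^n$. Let $\cG(Y)$ be the vector field with components $\partial_j\Phi_Y\cdot|D|\Phi_Y$. Put $\theta_l:=k_l\cdot Y$, and let $|D+k|$ be the Fourier multiplier with symbol $|\xi+k|$. Then
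\begin{equation}\label{G}
\cG(Y)=\sum_{l=0}^n(k_l+\nabla\theta_l)\,\im\big(e^{-i\theta_l}|D+k_l|e^{i\theta_l}\big).
\end{equation}
The field $\cG(Y)$ has mean zero, because $\partial_j|D|$ is skew-adjoint. Fix an integer $m>n/2$, and let $H^m_*$ be the space of fields in $H^m(\T^n;\R^n)$ with mean zero. By \eqref{G}, $\cG\colon H^{m+1}_*\to H^m_*$ is a smooth map, it commutes with translations, and $\cG(0)=0$. Its differential at $0$ is the Fourier multiplier with matrix symbol
\[
\sum_{l=0}^n\mu_l(\xi)\,k_l\otimes k_l,\qquad\mu_l(\xi):=\tfrac12\big(|\xi+k_l|+|\xi-k_l|\big)-|k_l| .
\]
We have $\mu_l\ge0$, with equality only on the segment $[-k_l,k_l]$. The vectors $k_0,\dots,k_n$ are pairwise non-parallel, and any $n$ of them form a basis. So the symbol is positive definite for every $\xi\ne0$. Since $\mu_l(\xi)\ge|\xi|-|k_l|$, it is bounded below by a positive multiple of $|\xi|$ on $\Z^n\setminus\{0\}$. The differential is therefore an isomorphism.

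By the inverse function theorem, $\cG$ has a smooth local inverse defined on a ball of $H^m_*$ centred at $0$. By local uniqueness, this inverse commutes with translations. For small $\eps$ let $Y:=\cG^{-1}(-f)$. The map
\[
\R^n\ni t\longmapsto Y(\cdot+t)=\cG^{-1}(-f(\cdot+t))\in H^{m+1}
\]
is smooth, so $Y\in C^\infty$. Differentiating this identity at $t=0$ shows that every derivative of $Y$ tends to zero in $H^{m+1}$ as $\eps\to0$. We take $\Phi:=\Phi_Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}
\emph{Step 1: making the errors negligible.} Let $v,\sigma,g$ be as in Proposition \ref{prop:v}. By Lemma \ref{lem:borel} there is $\phi\in\cI$ such that $|D|\phi+g\in\cI$ and $\phi\to0$ in $C^\infty$. By (N3), both $\phi$ and $|D|\phi+g$ are negligible. Set $b:=v+\phi$. Then $|D|b=\sigma+(|D|\phi+g)$ is tempered. By (N1), the families
\[
\tau:=\Pi_v|D|b,\qquad f_j:=\partial_jb\cdot|D|b=\partial_jv\cdot\tau+\partial_j\phi\cdot|D|b
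\]
are negligible. By (N2), $\tau$ and $f$ are smooth on $\T^n$ and tend to zero in $C^\infty$. Proposition \ref{prop:inner} gives
\begin{equation}\label{innerb}
\delta E(b)[X]=\int_{\T^n}f\cdot X\dd x\qquad\text{for all }X\in C^\infty(\T^n;\R^n).
\end{equation}
The left-hand side vanishes for constant $X$, so $f$ has mean zero. Let $\Phi$ be given by Lemma \ref{lem:ift}.

\emph{Step 2: the target and the map.} The field $|D|\Phi_0=(|k_l|e^{ik_l\cdot x})_l$ has no zeros, and so neither does $|D|\Phi$ for small $\eps$. Let $\mathbf n:=|D|\Phi/\big||D|\Phi\big|^2$, and define
\[
\Psi(x,\zeta):=\big(\Phi(x)-(\tau(x)\cdot\zeta)\,\mathbf n(x),\ \zeta+\phi(x)\big),\qquad(x,\zeta)\in\T^n\times\Sp^1 .
\]
This map is smooth, and $\Psi\to\Psi_0$ in $C^\infty$ as $\eps\to0$. We fix $\eps$ so small that $\Psi$ is an embedding and lies in the given neighbourhood of $\Psi_0$. Let $\cN$ be its image. Since $\tau\cdot v=0$, the map
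\[
u:=(\Phi,b)\quad\text{satisfies}\quad u(x)=\Psi(x,v(x))\in\cN\quad\text{for }x\notin\Sigma .
\]
By Proposition \ref{prop:v}, $u\in H^{1/2}(\T^n;\cN)$ is smooth outside $\Sigma$ and singular at every point of $\Sigma$.

\emph{Step 3: the equations.} At a point $x\notin\Sigma$, the tangent space $T_{u(x)}\cN$ is spanned by $\partial_1u,\dots,\partial_nu$ and by the derivative of $\Psi$ along the circle, which is
\[
\mathbf t:=\big(-(\tau\cdot iv)\,\mathbf n,\ iv\big).
\]
By Lemma \ref{lem:ift} and the definition of $\tau$,
\[
|D|u\cdot\partial_ju=-f_j+f_j=0,\qquad|D|u\cdot\mathbf t=-\tau\cdot iv+|D|b\cdot iv=0 .
\]
This is condition (i) of Lemma \ref{lem:crit} with $h=0$. Since $\Phi$ is smooth, we have $\delta E(\Phi)[X]=\sum_j\int X_j\,\partial_j\Phi\cdot|D|\Phi=-\int f\cdot X$. Adding \eqref{innerb} gives $\delta E(u)[X]=0$, which is condition (ii). The proof is complete.\qed

\subsection{Proof of Theorem \ref{main}}
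The implication (b)$\Rightarrow$(a) is \eqref{MS}. Assume (a). If $\Sigma$ is empty, take a constant map. Otherwise, note that Definition \ref{def:stat} with $a\equiv1$ and $h\equiv0$ is invariant under rigid motions and dilations. We may therefore assume that $\Omega\subset B_1$ and $\Sigma=\{0\}\times K$, with $K$ as in \eqref{K}. The other periodic copies of $\Sigma$ do not meet $\Omega$, so Theorem \ref{thm:torus} gives (b). The last assertion follows because $\R^{n-1}$ contains compact null sets of every Hausdorff dimension in $[0,n-1]$.\qed

\subsection{Proof of Theorem \ref{thm:noself}}
Near $\Sigma$, each of the three maps is equal to $v$ or has the component $v+\phi$, with $\phi$ smooth. So it is enough to consider $v$. Suppose that $v\in W^{t,q}$ near a point $(0,z_0)\in\Sigma$, with $tq>1$. By the Fubini property of Sobolev--Slobodeckij spaces \cite[Theorem 4.4]{Tri}, there are an interval $I$ around $0$ and a ball $B'$ around $z_0$ such that
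\[
\int_{B'}\|v(\cdot,z)\|^q_{W^{t,q}(I)}\dd z<\infty .
\]
Shrink $B'$ if necessary. For almost every $z\in B'\setminus K$, \eqref{values} and Morrey's embedding on $I$ give
\[
1\le|v(0,z)-v(\lambda(z),z)|\le c\,\lambda(z)^{t-1/q}\,\|v(\cdot,z)\|_{W^{t,q}(I)} .
\]
Hence $\lambda^{1-tq}$ is integrable on $B'\setminus K$. This is impossible, because $K$ has measure zero and, by \eqref{lambda}, $\lambda(z)\le c_N|z-z_0|^N$ for every $N$.\qed

\begin{thebibliography}{99}

\bibitem{Bet} F. Bethuel, On the singular set of stationary harmonic maps. {\em Manuscripta Math.} 78, 417--443 (1993).

\bibitem{DR} F. Da Lio, T. Rivi\`ere, Three-term commutator estimates and the regularity of $1/2$-harmonic maps into spheres. {\em Anal. PDE} 4, 149--190 (2011).

\bibitem{DMN1} C. De Filippis, G. Mingione, S. Nowak, Partial regularity in nonlocal systems I. {\em Adv. Math.}, to appear.

\bibitem{DMN2} C. De Filippis, G. Mingione, S. Nowak, Partial regularity in nonlocal systems II. arXiv:2602.18848 (2026).

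\bibitem{DSV} S. Dipierro, O. Savin, E. Valdinoci, All functions are locally $s$-harmonic up to a small error. {\em J. Eur. Math. Soc.} 19, 957--966 (2017).

\bibitem{Ev} L.C. Evans, Partial regularity for stationary harmonic maps into spheres. {\em Arch. Ration. Mech. Anal.} 116, 101--113 (1991).

\bibitem{Giu} E. Giusti, {\em Direct methods in the calculus of variations}. World Scientific (2003).

\bibitem{GM} E. Giusti, M. Miranda, Sulla regolarit\`a delle soluzioni deboli di una classe di sistemi ellittici quasi-lineari. {\em Arch. Ration. Mech. Anal.} 31, 173--184 (1968/69).

\bibitem{HXZ} Y. He, C.-L. Xiang, G.-F. Zheng, Optimal first order global regularity for fractional harmonic maps into spheres. arXiv:2611.19817 (2026).

\bibitem{JLY} W. Jiang, C. Li, W. Yu, Prescribed singular sets for stationary harmonic maps. arXiv:2609.21443 (2026).

\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire, Nonlocal self-improving properties. {\em Anal. PDE} 8, 57--114 (2015).

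\bibitem{MPS} V. Millot, M. Pegon, A. Schikorra, Partial regularity for fractional harmonic maps into spheres. {\em Arch. Ration. Mech. Anal.} 242, 747--825 (2021).

\bibitem{MS} V. Millot, Y. Sire, On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres. {\em Arch. Ration. Mech. Anal.} 215, 125--210 (2015).

\bibitem{Mor} C.B. Morrey, Partial regularity results for non-linear elliptic systems. {\em J. Math. Mech.} 17, 649--670 (1968).

\bibitem{Mos} R. Moser, Intrinsic semiharmonic maps. {\em J. Geom. Anal.} 21, 588--598 (2011).

\bibitem{Riv} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres. {\em Acta Math.} 175, 197--226 (1995).

\bibitem{Sch} C. Scheven, Partial regularity for stationary harmonic maps at a free boundary. {\em Math. Z.} 253, 135--157 (2006).

\bibitem{SU} R. Schoen, K. Uhlenbeck, A regularity theory for harmonic maps. {\em J. Differential Geom.} 17, 307--335 (1982).

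\bibitem{Sim} L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$. {\em Ann. of Math. (2)} 197, 1205--1234 (2023).

\bibitem{Tri} H. Triebel, {\em The structure of functions}. Birkh\"auser (2001).

\bibitem{Wh} B. White, Nonunique tangent maps at isolated singularities of harmonic maps. {\em Bull. Amer. Math. Soc.} 26, 125--129 (1992).

\end{thebibliography}

\end{document}
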